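\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\title{On the 1D Cubic Nonlinear Schr\"odinger Equation in Modulation Spaces and at the Endpoint of Finite Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\db{\bar\partial}
\def\wk{\rightharpoonup}
\def\ls{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
We study the focusing and the defocusing cubic Schr\"odinger equation on the line. First we prove that, up to a phase depending only on time, it is globally well-posed for large data in every modulation space $M_{p,q}$ with $1\le p\le\infty$ and $1<q<\infty$, with the weak-$*$ topology when $p=\infty$ (see Theorem \ref{A}). For $p<\infty$ the phase can be dropped exactly when $1/p+1/q>1/2$ (see Theorem \ref{B}). Then we reach a scaling critical space containing the Dirac mass: up to a constant phase, the equation is globally well-posed for finite measures, with a bound on the atoms in the focusing case (see Theorem \ref{C}). The main tool is a linear $\db$ problem whose coefficient is the initial datum itself, together with an a priori bound for it (see Lemma \ref{key}).
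\end{abstract}

\section{Introduction and statement of the main results}
The subject of this paper is the Cauchy problem
\begin{equation}\label{nls}
\left\{\begin{array}{ll}
iu_t+u_{xx}=2\sigma|u|^2u & (t,x)\in\R\times\R\\
u(0,x)=u_0(x) & x\in\R
\end{array}\right.
\end{equation}
with $\sigma=1$ (defocusing) or $\sigma=-1$ (focusing). It is globally well-posed in $L^2$ \cite{Ts}, and Schwartz data give global Schwartz solutions. Three features govern how far beyond $L^2$ one can go.

{\bf Scaling:} With $u$, also $u^\kappa(t,x):=\kappa^{-1}u(\kappa^{-2}t,\kappa^{-1}x)$ is a solution. This preserves the norms $\|u_0\|_{\dot H^{-1/2}}$ and $\|\hat u_0\|_{L^\infty}$, and the total variation of a measure.

{\bf Galilean invariance:} Translations in frequency also act on solutions. This suggests measuring the data in the modulation spaces,
$$\|u_0\|_{M_{p,q}}:=\Big(\sum_{k\in\Z}\|\Box_ku_0\|_{L^p}^q\Big)^{1/q},$$
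where $\Box_k$ is a smooth projection onto the frequencies in $[k-1,k+1]$. A large $q$ allows rough data, and a large $p$ allows slow decay. The Dirac mass belongs to $M_{p,q}$ only for $q=\infty$, which is the critical exponent.

{\bf Complete integrability:} The equation has a Lax pair \cite{ZS}. It is commonly used through the conservation laws or the scattering data. Neither is available for general data in $M_{p,q}$ with $p>2$.\\

Data of infinite mass were treated by Vargas and Vega \cite{VV} and by Gr\"unrock \cite{Gr}. Our starting point is the following theorem. Its local part is due to Guo, who also handled logarithmically subcritical Orlicz spaces, and its global part to Oh and Wang.

\begin{thm}(\cite{Guo}, \cite{OW})
The equation \eqref{nls} is globally well-posed in $M_{2,q}$ for $2\le q<\infty$.
\end{thm}

In the Sobolev scale, Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved global well-posedness for all $s>-1/2$, and norm inflation occurs at $s=-1/2$ \cite{Ki}. Less is known for slowly decaying data. B\'enyi and Okoudjou \cite{BO} proved local well-posedness in $M_{p,1}$. Further local results, and global ones for special exponents or with additional derivatives, are in \cite{CHKP}, \cite{DSS}, \cite{Sc} and \cite{Kl1}. Recently Klaus \cite{Kl2} proved global well-posedness of the defocusing equation in $M_{\infty,1}$, and Kotani, Wang, Xu and Zhang \cite{KWXZ} constructed global flows without decay assumptions. We are not aware of a global result in any $M_{p,q}$ with $p,q>2$.

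Our first theorem covers all these spaces. In its statement, $u$ is the Schwartz solution with datum $u_0$.

\begin{thm}\label{A}
Let $\sigma=\pm1$, $1\le p\le\infty$, $1<q<\infty$, and let $\mathcal B$ be the closed ball of any radius $R$ in $M_{p,q}$. There is a real function $\Theta(t,u_0)$ on $\R\times(\mathcal S\cap\mathcal B)$, vanishing at $t=0$, such that $S(t)u_0:=e^{i\Theta(t,u_0)}u(t)$ has the following properties.

1) For every $T$ we have $\sup_{|t|\le T}\|S(t)u_0\|_{M_{p,q}}\le C(p,q,R,T)\|u_0\|_{M_{p,q}}$.

2) If $u_{0,n}\in\mathcal S\cap\mathcal B$ converge in $\mathcal S'$ to $u_0$, then $S(t)u_{0,n}$ converges in $\mathcal S'$, locally uniformly in $t\in\R$. The limit $S(t)u_0$ depends only on $u_0$.

3) If $p<\infty$, the extended map $S$ is continuous from $\mathcal B$ to $C([-T,T];M_{p,q})$ for every $T$.

Modulo unimodular constants, $S(t)$ does not depend on $R$ and defines a one-parameter group on all of $M_{p,q}$.
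\end{thm}

The factor $e^{i\Theta}$ amounts to subtracting from the potential $2\sigma|u|^2$ a real function of time. It plays the role of the Wick ordering on the circle \cite{Ch}, \cite{GH}, and is given explicitly in \eqref{theta}. The next theorem decides when it is needed.

\begin{thm}\label{B}
Let $1\le p<\infty$ and $1<q<\infty$.

1) If $1/p+1/q>1/2$, then Theorem \ref{A} holds with $\Theta=0$. Thus \eqref{nls} itself is globally well-posed in $M_{p,q}$.

2) If $1/p+1/q\le1/2$, then for every $u_0\in\mathcal S$ and $t\ne0$ there are Schwartz data $u_{0,n}\to u_0$ in $M_{p,q}$ whose solutions satisfy $u_n(t)\to-u(t)$ in $M_{p,q}$.
\end{thm}

\begin{rem}
As in \cite{HKV}, well-posedness means that the solution map extends continuously from Schwartz data. We make no uniqueness claim among distributional solutions; for large $q$ the product $|u|^2u$ is not even defined. The constant in Theorem \ref{A} comes from a compactness argument and is not explicit.
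\end{rem}

\begin{rem}
Since $L^p\subset M_{p,\max(p,p')}$, Theorem \ref{B} gives a global solution for every $u_0\in L^p$ with $1<p<4$, and Theorem \ref{A} for all $1<p<\infty$, with no derivatives required. Theorem \ref{A} also applies to every $\sum_kc_ke^{i\lambda_kx}$ with separated real frequencies and $c\in\ell^q$.
\end{rem}

We turn to the endpoint. Kenig, Ponce and Vega \cite{KPV} showed that the Cauchy problem with datum $\delta_0$ is ill-posed, because of a logarithmically divergent phase. Banica and Vega \cite{BV} constructed solutions for sums of Dirac masses on a lattice after renormalizing the phase; see also \cite{BrV}. We show that for finite measures one constant phase is the only obstruction to convergence. Recall that $\mu_n\to\mu$ \emph{strictly} if $\mu_n\to\mu$ in $\mathcal S'$ and $|\mu_n|(\R)\to|\mu|(\R)$. Every finite measure is a strict limit of Schwartz functions.

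\begin{thm}\label{C}
Let $\mu$ be a finite complex measure on $\R$. If $\sigma=-1$, assume that $|\mu(\{y\})|<\pi/2$ for all $y$. There is a continuous function $u$ on $\{t\neq0\}$, solving the equation in \eqref{nls} in the sense of distributions, with the following property. Whenever Schwartz data $u_{0,n}$ converge strictly to $\mu$, there are real constants $\theta_n^\pm$ such that
$$e^{i\theta_n^\pm}u_n\to u\quad\text{locally uniformly on }\{\pm t>0\}.$$
Up to a constant phase on each half-plane, $u$ is determined by $\mu$ and depends continuously on it with respect to strict convergence.
\end{thm}

The sense in which $u$ attains the datum $\mu$ is given in Proposition \ref{trace}. The space $M_{2,\infty}$ cannot replace the space of measures, see Remark \ref{infl}.

All three theorems come from one observation. Fix $(t,x)$, and transport the Lax equations to this point from $(0,y)$, letting the base point $y=x-2t\re z$ depend on the spectral parameter $z$. The resulting matrix $Y(z)$, suitably normalized, solves
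\begin{equation}\label{explicit}
\db Y=t\,Y\begin{pmatrix}0&e^{it|z|^2}u_0(x-2t\re z)\\ \sigma e^{-it|z|^2}\bar u_0(x-2t\re z)&0\end{pmatrix},
\end{equation}
and $u(t,x)$ is read off from $Y$ at infinity (see Remark \ref{formula}). No scattering data occur. At frequency $\xi$, the problem sees the datum only near the point $x-2t\xi$, which is what the modulation norms control.

Several other ingredients are borrowed. The use of $\db$ problems for \eqref{nls} goes back to the steepest descent method of \cite{DMM}. Our scalar function $d$ corresponds to the scalar factor of Deift and Zhou \cite{DZ}, and Lemma \ref{key} is in the spirit of Zhou's vanishing lemma \cite{Zh}. Passing to the limit in a nonlinear function of the potential, here a Weyl function, is an idea used in \cite{HKV}.\\

{\bf Notations:} We write $z=\xi+i\eta$, $\jb s=(1+s^2)^{1/2}$, $v=\sigma\bar u$, $J=\mathrm{diag}(1,-1)$ and $\Sigma=\{|\eta|\le2\}$. The Cauchy transform is $\cC X(z)=\frac1\pi\int\frac{X(\zeta)}{z-\zeta}dA(\zeta)$, and $R_z=(\partial_x-iz)^{-1}$. The symbols of the $\Box_k$ are the integer translates of a real even function, and they sum to one. Convergence in $\mathcal S'$ is denoted by $\wk$.

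We fix a smooth $\phi\ge0$, supported in $[-1,1]$, with $\sum_{k}\phi(\cdot+k)=1$. We also fix a smooth even $\chi(\eta)\in[0,1]$, equal to $0$ for $|\eta|\le1$ and to $1$ for $|\eta|\ge2$, and put $\chi_0(\eta)=\chi(2\eta)$. Implicit constants may depend on the exponents and on the time bound $T\ge1$.\\

{\bf Organization of paper:} Section 2 treats the Lax operator at a fixed time. Section 3 sets up the $\db$ problem and proves a bound and a convergence statement for it. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Sections 4, 5 and 6.

\section{Modulation spaces and Weyl functions}

\begin{defi}
A weight is a function $w(x,\xi)=w_0(\log(e+|x|+|\xi|))$, where $w_0:[0,\infty)\to[1,\infty)$ is concave and nondecreasing. The norm of $F$ in $M^w_{p,q}$ is the $\ell^q$ norm of $c_k=\|w(\cdot,k)\Box_kF\|_{L^p}$.
\end{defi}

The choice $w=1$ is allowed. Every weight satisfies, for $|t|\le T$,
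\begin{equation}\label{wt}
w(x+s,\xi+\tau)\ls w(x,\xi)\log(e+|s|+|\tau|),\qquad w(x-2t\xi,\xi)\approx w(x,\xi).
\end{equation}

\begin{prop}\label{elem}
1) For $\kappa\ge1$, the map $F\mapsto F^\kappa=\kappa^{-1}F(\cdot/\kappa)$ is an isomorphism of $M^w_{p,q}$, and $\|F^\kappa\|_{M_{\infty,q}}\ls\kappa^{-1/q}\|F\|_{M_{\infty,q}}$.

2) Let $p,q<\infty$. Then $F_n\to F$ in $M_{p,q}$ if and only if $F_n\wk F$ and $(F_n)$ is bounded in $M^w_{p,q}$ for some unbounded weight.
\end{prop}

\noindent{\bf Proof of Proposition \ref{elem}:} The function $\Box_kF^\kappa$ involves only those $\Box_jF$ with $|j-\kappa k|\le\kappa+1$, so 1) follows from the inequalities of Young and H\"older. A convergent sequence has uniformly small tails in $|x|+|k|$, and so is bounded in $M^w_{p,q}$ if $w_0$ grows slowly enough. Conversely, the weight controls the tails, and $\Box_kF_n\to\Box_kF$ locally uniformly. $\square$\\

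Set $\ell(\xi)=\log(e+|\xi|)/\jb\xi$. By Young's inequality,
\begin{equation}\label{young}
\text{convolution with $\ell$ maps $L^{\nu}$ to $L^{\nu'}$ whenever }1\le\nu<\nu'\le\infty .
\end{equation}
Here $\nu'$ is any larger exponent, not the dual one. The same holds if one or both variables are discrete. We localize in space by means of
$$F^*(y,k)=\sup_s\jb s^{-2}|\Box_kF(y+s)|,\qquad\|F\|_y=\sum_kF^*(y,k).$$
Clearly $F^*(y+s,k)\ls\jb s^2F^*(y,k)$. Let $|\eta|\ge1/2$. On functions with spectrum in $[k-1,k+1]$, both the identity and $(k-z)R_z$ are convolutions with kernels that are uniformly $O(\jb s^{-10})$. Hence
\begin{equation}\label{star}
F^*(y,k)\ls\int\frac{|\Box_kF(y+s)|}{\jb s^{2}}ds,\qquad(R_zF)^*(y,k)\ls\frac{F^*(y,k)}{|k-z|}.
\end{equation}
Also $(F_1F_2)^*(y,k)\ls\sum_{|k-j-l|\le3}\|\Box_jF_1\|_\infty F_2^*(y,l)$. For $1<r<\infty$, H\"older's inequality then gives
\begin{equation}\label{prod}
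\begin{gathered}
\|F_1F_2\|_y\ls\|F_1\|_{M_{\infty,1}}\|F_2\|_y,\\
\sup_k(F_1F_2)^*(y,k)+\|R_z(F_1F_2)\|_y\ls\|F_1\|_{M_{\infty,r}}\|F_2\|_y .
\end{gathered}
\end{equation}
These bounds remain true with the $M_{\infty,1}$ norm in place of $\|\cdot\|_y$, and $M_{\infty,r}\cdot M_{\infty,1}\subset M_{\infty,r}$.\\

Next we recall some classical facts for Schwartz functions, see \cite{ZS} and \cite{FT}. The equation \eqref{nls} is the compatibility condition of
\begin{equation}\label{lax}
\psi_x=\big(\tfrac{iz}2J+Q\big)\psi,\quad\psi_t=\big(-\tfrac{iz^2}2J-zQ+iJ(Q_x-Q^2)\big)\psi,\quad Q=\begin{pmatrix}0&u\\v&0\end{pmatrix}.
\end{equation}
For $\eta>0$ the first equation has solutions $\psi^+\sim e^{izx/2}e_1$ at $+\infty$ and $\psi^-\sim e^{-izx/2}e_2$ at $-\infty$, holomorphic in $z$. Where $a(z)=\det(\psi^+,\psi^-)$ is not zero, put
$$M=(\psi^+,a^{-1}\psi^-)e^{-izxJ/2}.$$
Then $\det M=1$. As $|z|\to\infty$ we have $M=I+O(1/|z|)$ and $-izM_{12}\to u$, uniformly in $x$. For a Schwartz solution, $a$ is independent of $t$, and $Me^{\frac i2(zx-z^2t)J}$ solves both equations in \eqref{lax}.

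The \emph{Weyl functions} $f=\psi^-_1/\psi^-_2$ and $g=\psi^+_2/\psi^+_1$ satisfy
\begin{equation}\label{ric}
f_x=izf+u-vf^2,\qquad g_x=-izg+v-ug^2.
\end{equation}
If $\sigma=1$, then $(|\psi_1|^2-|\psi_2|^2)_x=-\eta|\psi|^2$, and therefore $|f|,|g|<1$.

We call $u\in\mathcal S$ \emph{regular} if $\psi_1^+$, $\psi_2^-$ and $a$ have no zeros for $\eta\ge1/2$. In that case
\begin{equation}\label{M}
M=\begin{pmatrix}1&f/(1-fg)\\ g&1/(1-fg)\end{pmatrix}e^{hJ},\qquad h(y,z)=-\int_y^\infty ug .
\end{equation}
Let $W(y,y';z)$ be the transfer matrix of the first equation in \eqref{lax} from $y'$ to $y$. Define
\begin{align*}
H(y,z)&=\int\phi(s)h(y+s,z)ds,&\rho(y,z)&=\partial_yH=\int\phi(s)(ug)(y+s)ds,\\
B(y,z)&=Me^{-HJ}-I,&B_s(y,z)&=W(y,y+s;z)e^{izsJ/2}-I.
\end{align*}
Both $I+B$ and $I+B_s$ have determinant one. The part of $\rho$ quadratic in $u$ is $\rho_2=\int\phi(s)(uR_{-z}v)(y+s)ds$.

The coefficient matrices in \eqref{lax} satisfy $X(\bar z)=X(z)^\dagger$, where $\dagger$ is the multiplicative involution
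$$X^\dagger=\begin{pmatrix}\bar X_{22}&\sigma\bar X_{21}\\ \sigma\bar X_{12}&\bar X_{11}\end{pmatrix}.$$
We extend $M$ and $B$ to $\eta\le-1/2$ by this rule, and the scalars $H$ and $\rho$ by $X(\bar z)=-\overline{X(z)}$.

The size of these objects will be measured by
$$\beta(y,z)=\sum_k\frac{u^*(y,k)}{1+|k-z|}\le\beta_\infty(z)=\sum_k\frac{\|\Box_ku\|_{L^\infty}}{1+|k-z|}\ls\jb\eta^{-1/r}\|u\|_{M_{\infty,r}}.$$
A bounded shift of $y$ or $z$ changes $\beta$ and $\beta_\infty$ by a bounded factor. With $c_k=\|w(\cdot,k)\Box_ku\|_{L^p}$, it follows from \eqref{wt} and \eqref{star} that
\begin{equation}\label{tb}
\|w(\cdot,k)u^*(\cdot,k)\|_{L^p}\ls c_k,\quad\|w(\cdot,\xi)\beta(\cdot,\xi)\|_{L^p}\ls\tilde\beta(\xi):=\sum_kc_k\ell(\xi-k).
\end{equation}

\begin{lem}\label{direct}
Let $1<r<\infty$. There is $\epsilon>0$ such that the following holds on the set $\|u\|_{M_{\infty,r}}\le\epsilon$.

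1) For $\eta\ge1/2$, \eqref{ric} has unique small solutions $f,g\in M_{\infty,1}$. They satisfy $|f|,|g|\le1/2$ and
$$\|f\|_{M_{\infty,1}}+\|g\|_{M_{\infty,1}}\ls\beta_\infty,\quad\|f\|_y+\|g\|_y\ls\beta,\quad\|f-R_zu\|_y\ls\beta_\infty\beta.$$
For any one $z$, the function $f(\cdot,z)$ determines $u$. If $u\in\mathcal S$, then $u$ is regular and $f,g$ are its Weyl functions.

2) Let $u\in\mathcal S$. For $|\eta|\ge1/2$,
$$|B|+|\rho|\ls\beta,\qquad B_{12}=R_zu+O(\beta_\infty\beta).$$
For $z\in\Sigma$ and $|s|\le1$, with $z_1=\xi+i$,
$$|B_s|\ls\beta,\qquad(B_s)_{12}=D_sR_{z_1}u+O(\beta_\infty\beta),$$
where $D_sF(y)=F(y)-e^{-izs}F(y+s)-i(z-z_1)\int_0^se^{-iz\tau}F(y+\tau)d\tau$.

3) If Schwartz functions $u_n$ in this set satisfy $u_n\wk u$, then $f_n\to f$ locally uniformly. Moreover $\rho$, $B$, $B_s$ and $W$, formed with $u_n$, converge locally uniformly in all their variables.
\end{lem}

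\noindent{\bf Proof of Lemma \ref{direct}:} 1) Write \eqref{ric} as $f=R_z(u-vf^2)$ and $g=R_{-z}(v-ug^2)$. By \eqref{star} and \eqref{prod} these are contractions on a small ball of $M_{\infty,1}$, holomorphic in $z$. This gives the first bound. The other two follow from
$$\|R_z(vf^2)\|_y\ls\epsilon\beta_\infty\|f\|_y$$
and its analogue for $g$. If $u$ and $u'$ have the same $f$, then $u-u'=(v-v')f^2$, which forces $u=u'$ because $f$ is small in $M_{\infty,1}$. For Schwartz $u$, both $f$ and $g$ vanish at infinity. Hence
$$\psi^-=e^{-izx/2+\int_{-\infty}^xvf}(f,1)^T,\qquad\psi^+=e^{izx/2+h}(1,g)^T,$$
and $a=\psi_1^+\psi_2^-(1-fg)\ne0$.

2) Since $ug=(\partial_x+1)R_i(ug)$, \eqref{prod} gives $|h(y+s)-h(y)|\ls\|R_i(ug)\|_y\ls\beta$ for $|s|\le1$. The claims on $\rho$ and $B$ now follow from \eqref{M}. In the lower half-plane we use $g=R_{-z}v+O(\beta_\infty\beta)$ and the symmetry.

For $B_s$, put $m(s)=M(y+s,z_1)e^{-h(y,z_1)J}$. Then $m=I+O(\beta)$ and $m_{12}=f(y+s,z_1)+O(\beta^2)$. The substitution $\psi=m\varphi$ turns the first equation of \eqref{lax} into
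\begin{equation}\label{gauge}
\varphi_s=\big(\tfrac{iz}2J+\tfrac i2(z-z_1)m^{-1}[J,m]\big)\varphi .
\end{equation}
The second coefficient is $O(\beta)$, and its $12$ entry is $i(z-z_1)f+O(\beta^2)$. Duhamel's formula gives $B_s=O(\beta)$ and $(B_s)_{12}=D_sf(\cdot,z_1)+O(\beta^2)$. It remains to apply 1).

3) Suppose that $F_n\wk0$ boundedly in $M_{\infty,r}$. Then each $F_n^*(y,k)$ tends to zero, and so $\|R_zF_n\|_y\to0$, by H\"older's inequality on the tails of the sum. Moreover $F_nF\wk0$ for each $F\in M_{\infty,1}$, as one sees by truncating $F$ in frequency. Now
$$f_n-f=R_z\big(u_n-u-(v_n-v)f^2\big)-R_z\big(v_n(f_n+f)(f_n-f)\big).$$
The first term tends to zero in $\|\cdot\|_y$, and the second is absorbed by \eqref{prod}. The same argument applies to $g_n$, and shows that $\|R_i(u_ng_n-ug)\|_y\to0$. So the increments of $h_n$ converge. Vitali's theorem gives local uniformity in $z$. The remaining claims follow from \eqref{M} and from \eqref{gauge}, which is valid for every $z\in\C$. $\square$\\

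The norm of $u$ can be recovered from $f$.

\begin{lem}\label{inverse}
Let $1<q\le r<\infty$ and $1\le p\le\infty$. If $u\in\mathcal S$ and $\|u\|_{M_{\infty,r}}\le\epsilon$, with $\epsilon=\epsilon(q,r)$ small, then
$$\|u\|_{M^w_{p,q}}\ls\big\|\,\|w(\cdot,k)\Box_kf(\cdot,k+3i)\|_{L^p}\big\|_{\ell^q_k}.$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{inverse}:} For $z=k+3i$ we have $\Box_ku=(\partial_x-iz)\Box_kf+\Box_k(vf^2)$. The first term is handled by Bernstein's inequality. By \eqref{prod} and \eqref{tb}, the weighted $L^p$ norm of the second is $O(\beta_\infty(k)\tilde\beta(k))$. Apply H\"older's inequality with $\beta_\infty\in\ell^{2r}$. By \eqref{young}, the $\ell^q$ norm of this product is $O(\epsilon\|u\|_{M^w_{p,q}})$, and it can be absorbed. $\square$

\section{The $\db$ problem and the a priori bound}

Let $b\ge0$ be constant on each interval $[k,k+1)$, or comparable to such a function. If $|X|\le b(\xi)1_\Sigma$, then for $1\le\nu<\infty$
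\begin{equation}\label{cauchy}
|\cC X(z)|\ls\int\frac{b(\xi')\,d\xi'}{1+|z-\xi'|}\ls\jb\eta^{-1/\nu}\|b\|_{L^\nu}.
\end{equation}
By Liouville's theorem, a bounded solution of $\db n=X$ equals $\cC X$ plus a constant. The following lemma takes the place of the conservation laws. It involves no smallness.

\begin{lem}\label{key}
Let $1<\nu<\infty$, and let $b$ be constant on each $[k,k+1)$, with $\|b\|_{L^\nu}\le K$. Let $N$ be a bounded continuous $2\times2$ matrix function on $\C$ that is holomorphic outside $\Sigma$, satisfies $N(\bar z)=N(z)^\dagger$, and tends to $I$ as $\eta\to\infty$. Put $A=\sup_{\eta=2}|N|$. Assume that
$$|\db N|\le bA\ \text{ everywhere},\qquad|\db N|\le b|N|\ \text{ where }b\le1 .$$
If $\sigma=-1$, assume that $|N|\le K$ on $\R$. If $\sigma=1$, assume that $\det N=1$, $|N_{21}|\le|N_{11}|$ and $|N_{12}|\le|N_{22}|$ for $\eta\ge2$. Then $A\le C(\nu,K)$.
\end{lem}

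\noindent{\bf Proof of Lemma \ref{key}:} Suppose that $A_j\to\infty$ along a sequence $N_j,b_j$. After translating by integers, $|N_j|\ge A_j/2$ at some point of $[0,1]+2i$. Since $N_j=I+\cC\db N_j$, the functions $N_j/A_j$ are uniformly bounded. So are their $\db$ derivatives. Along a subsequence they converge locally uniformly to a function $n$, and $b_j\to b\in L^\nu$ pointwise. The limit $n$ does not vanish identically in $\{\eta\ge2\}$, and for all large $L$
\begin{equation}\label{lim}
n=\cC\db n,\qquad|\db n|\le b1_\Sigma,\qquad|\db n|\le b|n|\ \text{ for }|\xi|\ge L.
\end{equation}

\begin{claim}\label{half}
We may assume that each entry of $n$ vanishes in at least one of the half-planes $\{\eta\ge2\}$ and $\{\eta\le-2\}$.
\end{claim}

\noindent{\bf Proof of Claim \ref{half}:} If $\sigma=-1$, then $n=0$ on $\R$, and we may replace $n$ by $n1_{\eta>0}$.

Let $\sigma=1$. For $\xi\in[k,k+1)$ let $m(\xi)$ be the maximum of $|n|$ on $[k,k+1]\times[-2,2]$. By \eqref{cauchy} and \eqref{lim},
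$$m\ls\ell*(bm+b1_{|\xi|\le L}).$$
We start from $m\in L^\infty$ and use H\"older's inequality and \eqref{young} repeatedly. Each step raises the reciprocal of the exponent of $m$ by $1/(2\nu)$, until we reach $bm\in L^1$. Then \eqref{cauchy} gives $|n|\ls\jb\eta^{-1}$.

The hypotheses give $|N_{11}N_{22}-1|\le|N_{11}N_{22}|$, so $n_{11}n_{22}$ has nonnegative real part in $\{\eta>2\}$. By Harnack's inequality, a positive harmonic function there cannot be $O(\eta^{-2})$. Hence $n_{11}n_{22}\equiv0$, and one column of $n$ vanishes for $\eta\ge2$. By symmetry the other column vanishes for $\eta\le-2$. This proves the claim.\\

For integers $4\le k\le k'$ put $\Lambda_\pm(z)=(1\mp iz/k)^k(1\mp iz/k')^{-k}$. This function is bounded and holomorphic in $\{\pm\eta\ge-2\}$. On $\Sigma$ we have $|\Lambda_+|\approx|\Lambda_-|\ls e^{|z|}$, with absolute constants. Multiply the entries of $n$ that vanish below $\Sigma$ by $\Lambda_+$, and the others by $\Lambda_-$. The resulting matrix $\tilde n$ is bounded, and each entry vanishes in a half-plane. Hence $\tilde n=\cC\db\tilde n$, and \eqref{lim} yields
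$$\|\tilde n\|_{L^\infty}\le C_L+C\|b1_{|\xi|\ge L}\|_{L^\nu}\|\tilde n\|_{L^\infty}.$$
Here $C$ does not depend on $L$, and neither constant depends on $k$ or $k'$. Fix $L$ so large that the last term can be absorbed, and let $k'\to\infty$. We obtain
$$|n(\xi+2i)|\ls(1+\xi^2/k^2)^{-k/2}\quad\text{uniformly in }k.$$
The choice $k=\lfloor|\xi|\rfloor$ shows that $n$ decays exponentially on the line $\eta=2$. A bounded holomorphic function in a half-plane with such boundary values is zero, because its logarithmic integral diverges. This is a contradiction. $\square$\\

Now let $u$ be a Schwartz solution with regular datum $u_0$, and fix $(t,x)$ with $|t|\le T$. From here on $H,\rho,B,B_s$ and $W$ belong to $u_0$. The first four are evaluated at $(y(z),z)$, where
$$y(z)=x-2t\xi,\qquad\db y=-t,\qquad z(x-y(z))-z^2t=t|z|^2 .$$
What matters in the last identity is that its right side is real.

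The function $H$ depends on the whole tail of $u_0$ and is not controlled by our norms. We compensate for it by
$$d=d_{t,x}=-t\,\cC[\chi_0\rho].$$
As $|\rho|+|\partial_y\rho|\le C(u_0)\jb y^{-2}|z|^{-1}$, the function $d$ is continuous and vanishes at infinity. It is purely imaginary on $\R$. Since $\db H=-t\rho$, the difference $d-H$ is holomorphic for $|\eta|>1$. We also have
\begin{equation}\label{d}
d(z)-d(z')=\frac t\pi\int\frac{(z-z')\chi_0\rho}{(z-\zeta)(z'-\zeta)}dA(\zeta),\qquad\partial_xd=\chi_0\rho-\cC[\rho\,\db\chi_0].
\end{equation}
The second identity holds because $\db\rho=-t\partial_y\rho$. The phase in Theorem \ref{A} will be, after a rescaling,
\begin{equation}\label{theta}
\Theta(t,u_0)=-2i\,d_{t,0}(0)=\frac{4t}\pi\im\int_{\eta>0}\chi_0(\eta)\frac{\rho(-2t\xi,z)}z\,dA(z).
\end{equation}

Let $E(y,z)$ be the matrix that transports solutions of \eqref{lax} from $(0,y)$ to $(t,x)$. It is entire in $z$, has determinant one, and satisfies $E(y,\bar z)=E(y,z)^\dagger$. Put
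$$\cE(y,z)=E(y,z)e^{-\frac i2(z(x-y)-z^2t)J},\qquad G(z)=\cE(y(z),z)e^{dJ},$$
and write $X^\sharp=e^{(\frac i2t|z|^2-d)J}Xe^{-(\frac i2t|z|^2-d)J}$. We have $E(y+s,z)=E(y,z)W(y,y+s;z)$, and $E$ transports $Me^{\frac i2(zx-z^2t)J}$. Therefore
\begin{equation}\label{frames}
\cE(y(z)+s,z)e^{dJ}=G(I+B_s^\sharp),\qquad M(t,x,z)e^{(d-H)J}=G(I+B^\sharp).
\end{equation}
The second matrix is holomorphic for $|\eta|>1$, because $a$ is conserved. We average the first one in $s$ and join it to the second:
$$N=(1-\chi)\int\phi(s)\cE(y(z)+s,z)ds\;e^{dJ}+\chi M(t,x,z)e^{(d-H)J}.$$
The $\db$ derivative of the integral is $t\int\phi'(s)\cE(y(z)+s,z)ds$. With $B_\phi=\int\phi(s)B_sds$, we get
\begin{equation}\label{N}
N=G(I+P^\sharp),\qquad\db N=G\,\Omega^\sharp,
\end{equation}
where $P=(1-\chi)B_\phi+\chi B$ and
\begin{equation}\label{Om}
\Omega=(B-B_\phi)\db\chi+t(1-\chi)\Big(\int\phi'(s)B_sds-\chi_0\rho\,(I+B_\phi)J\Big).
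\end{equation}
The matrices $P$ and $\Omega$ are built from the datum alone, and $\Omega$ is supported in $\Sigma$. For $\eta\ge2$, the Weyl function of $u(t)$ at $x$ is $N_{12}/N_{22}$.

\begin{prop}\label{bound}
Suppose that on $\Sigma$, wherever the terms are defined,
\begin{equation}\label{hyp}
|\re d|\le K,\qquad|B|+|\rho|+\sup_{|s|\le1}|B_s|\le b(\xi).
\end{equation}
Suppose also that $\|b\|_{L^\nu}\le K$ for some $1<\nu<\infty$, and that $b(\xi')\le Kb(\xi)$ for $|\xi-\xi'|\le1$. Then, with constants depending only on $\nu,K,T$,
$$|G|\ls1\ \text{ on }\Sigma,\qquad N=I+\cC[G\Omega^\sharp],\qquad|N-I|\ls\jb\eta^{-1/\nu}.$$
\end{prop}

\noindent{\bf Proof of Proposition \ref{bound}:} Outside $\Sigma$, the matrix $N$ is bounded and tends to $I$ at infinity. Let $A=\sup_{\eta=2}|N|$. By \eqref{frames}, $|G|\ls A$ on $\partial\Sigma$.

On the rectangle $\Sigma\cap\{|\xi-\xi_0|\le1/(2T)\}$, \eqref{frames} shows that $|G|$ is comparable to the norm of the entire function $\cE(y(\xi_0),\cdot)$. Let $m(\xi)=\max_{|\eta|\le2}\log^+(|G|/A)$. The two constants theorem on this rectangle gives $\theta=\theta(T)>0$ such that
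$$m(\xi_0)\le C+(1-\theta)\sup_{|\xi-\xi_0|\le1}m(\xi).$$
By Gronwall's inequality in \eqref{lax}, $m$ grows at most quadratically. Iterating the last inequality therefore gives $m\le C/\theta$. Thus $|G|\ls A$ on $\Sigma$.

By \eqref{N}, $|\db N|\ls bA$ everywhere, and $|\db N|\ls b|N|$ where $b$ is small. If $\sigma=-1$, then $G\in SU(2)$ on $\R$, so $|N|\ls1$ there. If $\sigma=1$, the Weyl functions of $u(t)$ are bounded by one. So Lemma \ref{key} applies, with a step function comparable to $b$, and gives $A\ls1$. The remaining claims follow from \eqref{cauchy}. $\square$\\

For a matrix $X$ write $\hat X=e^{i\Theta J/2}Xe^{-i\Theta J/2}$, so that $\hat X_{12}=e^{i\Theta}X_{12}$.

\begin{prop}\label{conv}
Consider regular data $u_{0,n}$ and points $(t_n,x_n)\to(t,x)$ for which the hypotheses of Proposition \ref{bound} hold with fixed $\nu,K$. Suppose that
$$W_n(0,y_n(z);z),\qquad P_n(z),\qquad d_n(z)-i\Theta_n/2$$
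are locally uniformly bounded and converge almost everywhere in $\C$. Then $\hat G_n$ converges almost everywhere, and $\hat N_n$ converges locally uniformly outside $\Sigma$.
\end{prop}

\noindent{\bf Proof of Proposition \ref{conv}:} Let $Z_n(z)=e^{i\Theta_nJ/2}E_n(0,z)$. Then $\hat G_n=Z_n\Pi_n$, where
$$\Pi_n=W_n(0,y_n(z);z)\,e^{(d_n-\frac i2\Theta_n-\frac i2t_n|z|^2)J}.$$
Outside $\Sigma$, \eqref{N} similarly gives $\hat N_n=Z_n\Pi_n'$, with $\Pi'_n=\Pi_n(I+\widehat{P_n^\sharp})$. The matrices $\Pi_n$ and $\Pi_n'$ have determinant one, are locally uniformly bounded, and converge almost everywhere. By Proposition \ref{bound}, the entire functions $Z_n$ form a normal family.

Let $Z$ and $Z'$ be two of its limit points. Almost everywhere, $Z'Z^{-1}$ is the quotient of two limits of $\hat G_n$ on $\Sigma$, and of two limits of $\hat N_n$ outside $\Sigma$. It is therefore bounded, and it tends to $I$ as $\eta\to\infty$. By Liouville's theorem $Z'=Z$. So $Z_n$ converges, and the proposition follows. $\square$

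\begin{rem}\label{formula}
The matrix in \eqref{explicit} is $Y(z)=\cE(y(z),z)$, and the equation follows from $\partial_yE=-E(\frac{iz}2J+Q(0,y))$. In the setting of Proposition \ref{bound}, $Y$ is bounded and tends to $I$ as $\eta\to\infty$, and by Liouville's theorem it is the only such solution. For $t\ne0$, \eqref{frames} shows that $u(t,x)=\lim(-iz)Y_{12}(z)$ along the ray $\arg z=\pi/4$.
\end{rem}

\section{Estimates in $M_{p,q}$ and proof of Theorem \ref{A}}

Fix $1<q<\infty$ and put $r=2q$. Let $\epsilon$ be small enough for Lemma \ref{direct}, and for Lemma \ref{inverse} with the pairs $(q,r)$ and $(r,r)$. Let $u$ be a Schwartz solution with $\|u_0\|_{M_{\infty,q}}\le\epsilon$. The functions $\beta,\beta_\infty,\tilde\beta$ and $c_k$ now refer to $u_0$. Put $\gamma=\ell*\beta_\infty$ on $\R$. Then $\beta_\infty\ls\gamma$, and $\|\gamma\|_{L^\nu}\ls1$ for every $\nu>q$.

We have $|\rho|\ls\jb\eta^{-1/q}$. The first identity in \eqref{d}, with $z'=\xi$, therefore gives $|\re d|\ls1$ on $\Sigma$. By Lemma \ref{direct}, Proposition \ref{bound} applies with $b=C\beta_\infty$, uniformly in $x\in\R$ and $|t|\le T$. Together with \eqref{cauchy}, \eqref{d} and \eqref{N}, it gives
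\begin{gather}
|N(z)-I|\ls\int\frac{\beta(x-2t\xi',\xi')}{1+|z-\xi'|}d\xi'\ls\gamma(\xi)\quad\text{on }\C,\label{NI}\\
|G-I|+|\partial_xd|\ls\gamma(\xi)\quad\text{on }\Sigma.\label{GI}
\end{gather}
Let $f=f(t,x,z)$ be the Weyl function of $u(t)$, with $\eta\ge2$. Since $f=N_{12}+f(1-N_{22})$,
\begin{equation}\label{fN}
|f|\le1\quad\Longrightarrow\quad|f|\le2|N-I|\ \text{ and }\ |f-N_{12}|\le2|N-I|^2 .
\end{equation}

We first prove a bound with a loss in the exponent, and then remove the loss.

\begin{lem}\label{rough}
For all large $\kappa$, depending only on $q$ and $T$, we have $\|u(t)^\kappa\|_{M_{\infty,r}}\le\epsilon$ for $|t|\le T$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{rough}:} The bound holds at $t=0$ by Proposition \ref{elem}. Suppose that it holds at some time $t$. The Weyl function of $u(t)^\kappa$ is $f(t,x/\kappa,\kappa z)$. By \eqref{NI} and \eqref{fN}, its value at $z=k+3i$ is $O(\Gamma(\kappa k))$, where
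$$\Gamma(\xi)=\int\frac{\beta_\infty(\xi')}{\kappa+|\xi-\xi'|}d\xi'\ls\gamma(\xi).$$
On an interval of length $\kappa$, $\Gamma$ varies by at most a factor of two. Hence $\|\Gamma(\kappa k)\|_{\ell^r_k}\ls\kappa^{-1/r}$. By Lemma \ref{inverse}, $\|u(t)^\kappa\|_{M_{\infty,r}}\ls\kappa^{-1/r}$, which is less than $\epsilon/2$ for large $\kappa$. Continuity in $t$ completes the proof. $\square$

\begin{thm}\label{apriori}
Let $1\le p\le\infty$ and let $w$ be a weight. Every Schwartz solution with $\|u_0\|_{M_{\infty,q}}\le R$ satisfies
$$\sup_{|t|\le T}\|u(t)\|_{M^w_{p,q}}\le C(p,q,R,T)\|u_0\|_{M^w_{p,q}}.$$
\end{thm}

\noindent{\bf Proof of Theorem \ref{apriori}:} Rescale once by Proposition \ref{elem} and once more by Lemma \ref{rough}, enlarging $T$ accordingly. We may then assume that $\|u_0\|_{M_{\infty,q}}\le\epsilon$ and $\|u(t)\|_{M_{\infty,r}}\le\epsilon$ for $|t|\le T$. By Lemma \ref{inverse}, it suffices to estimate $\Box_kf(t,\cdot,k+3i)$.

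By \eqref{Om} and Lemma \ref{direct}, $\Omega_{12}=(L_zu_0)(y)+O(\beta_\infty\beta)$. Here $L_z$ is a linear combination of $R_z$ and of averages of $D_sR_{z_1}$. It commutes with translations, and by \eqref{star}
$$|\Box_kL_zu_0(y)|\ls\frac{u_0^*(y,k)}{\jb{\xi-k}},\qquad|L_zu_0(y)|\ls\beta(y,\xi).$$
Using \eqref{GI}, we get
\begin{equation}\label{lin}
(G\Omega^\sharp)_{12}=e^{it|z|^2-2d_{t,x}(z)}(L_zu_0)(x-2t\xi)+O\big(\gamma(\xi)\beta(x-2t\xi,\xi)\big).
\end{equation}
Apply $\Box_k$ in the variable $x$. Since $\beta(y+s,\xi)\ls\jb s^2\beta(y,\xi)$, the error term keeps its bound. By \eqref{GI},
$$|e^{-2d_{t,x}}-e^{-2d_{t,x'}}|\ls|x-x'|\gamma(\xi),$$
so moving $\Box_k$ past the exponential produces an error of the same size.

Now take the Cauchy transform at $k+3i$. The difference $f-N_{12}$ is estimated by \eqref{fN}, using each of the two bounds in \eqref{NI} once. This gives
\begin{multline*}
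|\Box_kf(t,\cdot,k+3i)(x)|\ls\int\frac{u_0^*(x-2t\xi,k)}{\jb{\xi-k}^2}d\xi\\
+\int\big(\gamma(\xi)+\gamma(k)\big)\frac{\beta(x-2t\xi,\xi)}{\jb{\xi-k}}d\xi .
\end{multline*}
By \eqref{wt}, both $w(x-2t\xi,k)$ and $w(x-2t\xi,\xi)$ dominate $w(x,k)$ up to a factor $C\log(e+|\xi-k|)$. Hence \eqref{tb} implies
$$\|w(\cdot,k)\Box_kf(t,\cdot,k+3i)\|_{L^p}\ls c_k+\ell*(\gamma\tilde\beta)(k)+\gamma(k)\,(\ell*\tilde\beta)(k).$$
Choose $\nu$ with $\max(1,q/2)<\nu<q$. Then
$$\|\gamma\tilde\beta\|_{L^\nu}\le\|\gamma\|_{L^{2\nu}}\|\tilde\beta\|_{L^{2\nu}}\ls\|c\|_{\ell^q},$$
so the second term is controlled in $\ell^q$ by \eqref{young}. In the third term we put both factors in $\ell^{2q}$. $\square$\\

\noindent{\bf Proof of Theorem \ref{A}:} Part 1) is Theorem \ref{apriori} with $w=1$, since $M_{p,q}\subset M_{\infty,q}$. After a rescaling that depends only on $R$ and $q$, all the data satisfy $\|u_0\|_{M_{\infty,q}}\le\epsilon$. In the rescaled variables we define $\Theta$ by \eqref{theta}.

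For 2), let $u_{0,n}\wk u_0$ and $t_n\to t$, and fix $x$. We check the hypotheses of Proposition \ref{conv}. Lemma \ref{direct} takes care of $W_n$ and $P_n$. Next,
\begin{equation}\label{split}
d_{t,x}(z)-\tfrac i2\Theta=\big(d_{t,x}(z)-d_{t,x}(0)\big)+\int_0^x\partial_{x'}d_{t,x'}(0)\,dx' .
\end{equation}
Both terms are given by \eqref{d}. The integrands there converge locally uniformly, apart from the fixed integrable kernels. The tails of the integrals are uniformly small, because $|\rho_n|\ls\jb\eta^{-1/q}$ and because $\beta_\infty$ is bounded in $L^r(\R)$. So \eqref{split} is locally bounded and converges.

It follows that $\hat N_{12}/\hat N_{22}$, which is the Weyl function of $S(t_n)u_{0,n}$, converges for every $x$ and all large $\eta$. The sequence $S(t_n)u_{0,n}$ is bounded in $M_{\infty,q}$, hence precompact in $\mathcal S'$. After a rescaling, parts 1) and 3) of Lemma \ref{direct} show that all its limit points have the same Weyl function and thus coincide. So it converges. Interlacing two sequences shows that the limit depends only on $t$ and $u_0$. As $t_n\to t$ was arbitrary, the convergence is locally uniform in time.

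For 3), suppose in addition that $u_{0,n}\to u_0$ in $M_{p,q}$. By Proposition \ref{elem} and Theorem \ref{apriori}, $S(t_n)u_{0,n}$ is bounded in $M^w_{p,q}$ for an unbounded weight. Hence it converges in $M_{p,q}$. Since $\mathcal S\cap\mathcal B$ is dense in $\mathcal B$, a diagonal argument gives the joint continuity of $S$ on $\R\times\mathcal B$, which proves 3).

Finally, take $\Phi$ with $\hat\Phi\in C_c^\infty$ and $\Phi(0)=1$. For any $u_0\in M_{p,q}$, the Schwartz functions $\Phi(\cdot/n)\sum_{|k|\le n}\Box_ku_0$ are bounded in $M_{p,q}$ and converge to $u_0$ in $\mathcal S'$. So $S(t)u_0$ is defined once $R$ is large, also when $p=\infty$. If $e^{i\theta_n}u_n(t)$ and $e^{i\theta'_n}u_n(t)$ both converge, their limits differ by a unimodular constant. This gives the independence of $R$. It also gives the group law, on applying 2) to the bounded sequence $S(s)u_{0,n}$. $\square$

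\begin{rem}\label{infl}
For $\sigma=1$ the bound in Theorem \ref{A} fails at $q=\infty$, for every $p$ and arbitrarily small data. The reason is that $\|\hat u_0\|_{L^\infty}$ does not control the scattering data; compare \cite{MTT}. Let $\varphi$ be an even cutoff with values in $[0,1]$, equal to $1$ near $0$, and put
$$U=\epsilon\,\frac{\varphi(x)-\varphi(x/\delta)}x+iU_1,$$
where $U_1\ge0$ is a bump of integral $\epsilon$ supported in the gap around $0$. Then $\|\hat U\|_{L^\infty}\ls\epsilon$, and $u_{0,n}=nU(n\,\cdot)$ has norm $O(\epsilon)$ in $M_{1,\infty}$. At $z=0$ the transfer matrix is $e^{LX_1}e^{\epsilon X_2}e^{-LX_1}$, with $X_1,X_2$ anticommuting Hermitian involutions and $L=\epsilon\log(1/\delta)$. So $|a(0)|\to\infty$ as $\delta\to0$. By scaling and the long time asymptotics of \cite{DZ}, $u_n(1,x)$ converges locally uniformly, up to constant phases, to $(\log|a(0)|/2\pi)^{1/2}e^{ix^2/4}$. This is arbitrarily large in $M_{\infty,\infty}$.
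\end{rem}

\section{Estimates for the phase and proof of Theorem \ref{B}}

We keep the rescaled variables of Section 4.

\begin{lem}\label{rho}
For $\eta\ge1/2$,
$$|\rho_2(y,z)|\ls\sum_{k,l}\frac{u_0^*(y,k)\,u_0^*(y,l)}{\jb{k-l}^{10}|l-z|},\qquad|\rho-\rho_2|\ls\beta_\infty\beta^2 .$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{rho}:} The product $\Box_kF_1\,\Box_lF_2$ has its spectrum within distance $2$ of $k+l$. Projecting $\phi$ onto the corresponding band, we get
$$\Big|\int\phi(s)(F_1F_2)(y+s)ds\Big|\ls\sum_{k,l}\jb{k+l}^{-10}F_1^*(y,k)F_2^*(y,l).$$
Take $F_1=u_0$. The choice $F_2=R_{-z}v_0$ gives the first bound. The choice $F_2=R_{-z}(u_0g^2)$ gives the second, since $(u_0g^2)^*\ls\beta_\infty\beta$ by \eqref{prod}. $\square$\\

\noindent{\bf Proof of Theorem \ref{B}:}

\noindent{\bf Case 1:} $1/p+1/q>1/2$. By Lemma \ref{rho} and the Cauchy--Schwarz inequality, for small $\delta>0$,
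$$|\rho(y,z)|\ls_\delta\sum_k u_0^*(y,k)^2|k-z|^{\delta-1}.$$
Moreover $\int_{1/2}^\infty(|k-z||z|)^{\delta-1}d\eta\ls(1+|k|+|\xi|)^{2\delta-1}$. Substituting $y=-2t\xi$, we see that the region $|z|\ge L$ contributes to \eqref{theta} at most
$$CL^{-\delta}\sum_k\int\frac{u_0^*(y,k)^2}{(1+|k|+|y|)^{1-2\delta}}dy\ls L^{-\delta}\|u_0\|_{M_{p,q}}^2,$$
uniformly for $|t|\le T$. The last step is H\"older's inequality. It requires $(1-2/p)_++(1-2/q)_+<1-2\delta$, which holds for small $\delta$.

On $|z|\le L$ we use Lemma \ref{direct}, part 3). It follows that $\Theta(t_n,u_{0,n})$ converges whenever $t_n\to t$ and $u_{0,n}\wk u_0$ in $\mathcal B$. So the factor $e^{i\Theta}$ can be dropped from Theorem \ref{A}.\\

\noindent{\bf Case 2:} $1/p+1/q\le1/2$. In this case $q>2$. With $\Phi$ as in the proof of Theorem \ref{A} and a large integer $\lambda$, put
$$\omega_\lambda(x)=\lambda^{-1/2}\Phi(x/\lambda)\sum_{\lambda\le j<2\lambda}e^{2\pi ijx}.$$
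Then $\|\omega_\lambda\|_{M_{p,q}}\ls\lambda^{1/p+1/q-1/2}\le1$ and $\|\omega_\lambda\|_{M_{\infty,q}}\to0$.

\begin{claim}\label{kick}
For each $t\ne0$ there is $K_t\ne0$ such that, for every $c>0$ and every $u_0\in\mathcal S$ with $\|u_0\|_{M_{\infty,q}}<\epsilon$,
$$\lim_{\lambda\to\infty}\Theta(t,u_0+c\omega_\lambda)=\Theta(t,u_0)+K_tc^2 .$$
\end{claim}

Apply the claim $n$ times in succession, with $c^2=\pi/(n|K_t|)$ and rapidly increasing $\lambda_1,\dots,\lambda_n$. We obtain $u_{0,n}=u_0+c\sum_i\omega_{\lambda_i}$ with $|\Theta(t,u_{0,n})-\Theta(t,u_0)|\to\pi$. The spectra of the $\omega_{\lambda_i}$ are far apart, so $\|u_{0,n}-u_0\|_{M_{p,q}}\ls n^{1/q-1/2}\to0$. Theorem \ref{A} now gives $u_n(t)\to-u(t)$.\\

\noindent{\bf Proof of Claim \ref{kick}:} For the datum $u_0+c\omega_\lambda$ we have, uniformly in $\lambda$,
$$\beta_\infty(z)\ls\frac1{|z|}+\frac{\lambda^{1/2}\log\lambda}{\lambda+|z|}\ls|z|^{-2/5}.$$
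Thus $|\rho-\rho_2|\ls|z|^{-6/5}$. By dominated convergence, the contribution of $\rho-\rho_2$ to $\Theta$ tends to its value for $u_0$. By the bilinear form of Lemma \ref{rho}, the terms of $\rho_2$ that contain both $u_0$ and $\omega_\lambda$ are $O(\lambda^{-1/2}\jb y^{-2}|z|^{-1})$. Their contribution tends to zero.

It remains to compute $\rho_2$ for $\omega_\lambda$. For $k=2\pi j$,
$$R_{-z}\big(\bar\Phi(\cdot/\lambda)e^{-ik\cdot}\big)(x)=\frac{e^{-ikx}}{i(z-k)}\big(\bar\Phi(x/\lambda)+O(\lambda^{-1})\big),$$
and the same error bound holds for the derivatives of the bracket. Since $\int\phi(s)e^{2\pi ijs}ds=0$ for $j\neq0$, we obtain
$$\rho_2(y,z)=\frac\sigma\lambda\sum_j\frac{|\Phi(y/\lambda)|^2}{i(z-2\pi j)}+O\Big(\frac{\jb{y/\lambda}^{-2}\log\lambda}{\lambda(\lambda+|z|)}\Big).$$
The error contributes $O(\lambda^{-1}\log\lambda)$ to $\Theta$. In the main term we replace $z$ by $\lambda z$ and use
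$$\im\int_0^\infty\frac{d\eta}{iz(z-k)}=\frac\pi k1_{0<\xi<k}\qquad(k>0).$$
The sum over $j$ becomes a Riemann sum, with limit
$$K_t=4\sigma t\int_1^2\frac1{2\pi\tau}\int_0^{2\pi\tau}|\Phi(-2t\xi)|^2d\xi\,d\tau\neq0 .$$
This proves the claim and the theorem. $\square$

\section{Finite measures and proof of Theorem \ref{C}}

Let Schwartz functions $u_{0,n}$ converge strictly to $\mu$. Then $|u_{0,n}|\to|\mu|$ against bounded continuous functions. Choose $\alpha>\max_y|\mu(\{y\})|$, with $\alpha<\pi/2$ if $\sigma=-1$. Put $c=1/2$ if $\sigma=1$, and $c=\sin(2\alpha)/(4\alpha)$ if $\sigma=-1$. In this section the role of $\beta$ is played by
$$\beta_n=e^{-c|\cdot|}*|u_{0,n}|,$$
which converges to $e^{-c|\cdot|}*|\mu|$ uniformly and in $L^1$. As $\kappa\to\infty$, $\sup(e^{-c\kappa|\cdot|}*|\mu|)$ tends to the mass of the largest atom. After rescaling and discarding finitely many terms, we may therefore assume that $\sup\beta_n<\alpha$.

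\begin{lem}\label{meas}
Each $u_{0,n}$ is regular. Uniformly in $n$, we have $|B|+|\rho|\ls\beta_n(y)$ for $|\eta|\ge1/2$, and $|B_s|\ls\beta_n(y)$ for $z\in\Sigma$ and $|s|\le1$. The functions $\rho$, $B$, $B_s$ and $W$ converge as $n\to\infty$ along any convergent sequence of arguments whose limiting spatial points are not atoms of $\mu$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{meas}:} Let $\vartheta=\arctan|f|$ if $\sigma=-1$, and $\vartheta=\operatorname{artanh}|f|$ if $\sigma=1$. By \eqref{ric}, respectively,
$$\vartheta'\le|u_{0,n}|-\tfrac\eta2\sin2\vartheta,\qquad\vartheta'\le|u_{0,n}|-\tfrac\eta2\sinh2\vartheta .$$
So $\vartheta'\le|u_{0,n}|-c\vartheta$ as long as $\vartheta\le\alpha$. By continuity, $\vartheta(y)\le\int_{-\infty}^ye^{-c(y-s)}|u_{0,n}|ds$ for all $y$. The same argument, run from $+\infty$, applies to $g$. The two angles thus add up to at most $\beta_n(y)<\alpha$. Hence $|f|+|g|\ls\beta_n$ and $1-|fg|\gtrsim1$. This proves regularity and, by \eqref{M}, the bounds on $B$ and $\rho$. The bound on $B_s$ is Gronwall's inequality.

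For the convergence, parametrize the curve $y\mapsto(y,\int_{-\infty}^yu_{0,n})$ by $y+\int_{-\infty}^y|u_{0,n}|$. These curves are uniformly Lipschitz. Any locally uniform limit follows the graph of $\mu((-\infty,y])$ away from the atoms. Over an atom $y$ it has displacement $\mu(\{y\})$ and length at most $|\mu(\{y\})|$, so it is a segment. Hence the limit is unique up to parametrization.

Solutions of linear equations, and Stieltjes integrals, converge when their driving paths converge uniformly with bounded Lipschitz constants. The masses of $|u_{0,n}|$ near infinity are uniformly small. So $W$, $\psi^\pm$ and $h$ converge away from the atoms, and the lemma follows. $\square$\\

We denote the limit of $W$ by $W_\mu$. It is the transfer matrix with potential $\mu$, in which an atom of mass $m$ contributes the factor $\exp\left(\begin{smallmatrix}0&m\\ \sigma\bar m&0\end{smallmatrix}\right)$.\\

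\noindent{\bf Proof of Theorem \ref{C}:} Let $(t_n,x_n)\to(t,x)$ with $t\ne0$, and put $b_n(\xi)=C\beta_n(x_n-2t_n\xi)$. These functions are uniformly bounded, vary by bounded factors on unit intervals, and converge in $L^1$. Since $|\rho|\le b_n(\xi)$ for all $|\eta|\ge1/2$, the integrals in \eqref{d} converge absolutely, with uniformly small tails. As in Section 4, it follows that $|\re d|\ls1$ on $\Sigma$ and that \eqref{split} converges. Thus Propositions \ref{bound} and \ref{conv} apply.

This time $\db N$ is integrable. Multiply $N_{12}=\cC[(G\Omega^\sharp)_{12}]$ by $-iz$ and let $z\to i\infty$. We obtain
$$e^{i\Theta_n}u_n(t_n,x_n)=\frac1{i\pi}\int_\Sigma\big(\hat G_n\widehat{\Omega_n^\sharp}\big)_{12}\,dA .$$
The integrand converges almost everywhere and is $O(b_n)$. So the integral converges. As the points $(t_n,x_n)$ were arbitrary, $e^{i\Theta(t,u_{0,n})}u_n$ converges locally uniformly on $\{t\ne0\}$.

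Next we replace the phase by a constant. Let $t>0$, the other case being the same. Substituting $y=-2t\xi$ in \eqref{theta} gives
$$\Theta(t)=\frac2\pi\im\int_\R\int_0^\infty\chi_0(\eta)\frac{\rho(y,z)}z\,d\eta\,dy,\qquad z=-\frac y{2t}+i\eta .$$
For fixed $y$, the function $\rho/z$ is holomorphic in $z$. We differentiate in $t$ and integrate by parts in $\eta$:
$$\Theta'(t)=\frac1{\pi t^2}\re\int_\R\int_0^\infty\chi_0'(\eta)\,\frac yz\,\rho(y,z)\,d\eta\,dy .$$
Since $|y/z|\le2t$, the integrand is $O(t\beta_n(y))$. So $\Theta(t,u_{0,n})-\Theta(1,u_{0,n})$ converges locally uniformly for $t>0$, and we may take $\theta_n^\pm=\Theta(\pm1,u_{0,n})$.

The limit $u$ solves the equation, being a locally uniform limit of solutions. Interlacing two approximating sequences shows that it is determined by $\mu$ up to constant phases. The continuity in $\mu$ follows by a diagonal argument. $\square$\\

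The example of \cite{KPV} shows that $u(t)$ need not have a limit as $t\to0$. Its transfer matrices do have a limit, up to phases.

\begin{prop}\label{trace}
Let $u$ be the solution in Theorem \ref{C}, and suppose that $x$ and $x'$ are not atoms of $\mu$. There are real functions $\theta(t),\theta'(t)$ such that, for every $z\in\C$,
$$e^{i\theta(t)J}\,W_{u(t)}(x,x';z)\,e^{-i\theta'(t)J}\to W_\mu(x,x';z)\qquad\text{as }t\to0 .$$
\end{prop}

\noindent{\bf Proof of Proposition \ref{trace}:} Let $\kappa=|t|^{-1/2}\ge1$. Denote by $E_{n,x}(z)$ the transport matrix of $u_n$ from $(0,x)$ to $(t,x)$. It equals the transport matrix of $u_n^\kappa$ from $(0,\kappa x)$ to $(\pm1,\kappa x)$ at the spectral parameter $z/\kappa$.

The bounds of this section hold for $u_n^\kappa$ at time $\pm1$, uniformly in $\kappa$. By Proposition \ref{bound} and \eqref{frames}, the latter matrix is uniformly bounded on the disc of radius $1/2$. Its value at the center is $G(0)e^{-d(0)J}$, with $d(0)$ purely imaginary. Cauchy's estimate, \eqref{cauchy} and \eqref{N} give, for $|z|\le\kappa/4$,
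$$|E_{n,x}(z)-e^{-d(0)J}|\ls\frac{|z|}\kappa+\int\frac{|u_{0,n}(y)|}{1+\kappa|x-y|}dy .$$
If we let $n\to\infty$ and then $\kappa\to\infty$, the right side tends to $|\mu|(\{x\})=0$. The same holds for $x'$. Finally,
$$W_{u_n(t)}(x,x';z)=E_{n,x}(z)\,W_{u_{0,n}}(x,x';z)\,E_{n,x'}(z)^{-1},$$
and a constant phase in $u_n$ conjugates the left side by a diagonal unitary matrix. For each $t$, we pass to the limit along a subsequence on which the diagonal unitary factors converge. $\square$

\end{document}
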